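\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsfonts,amsmath,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\tilde}{\widetilde}
\renewcommand{\bar}{\overline}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
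\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\kd}{\mathfrak{d}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\el}{\mathbf{l}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\bs}{\backslash}

\title{Zero-free strips for almost all adjoint $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 2$, and let $\pi$ run through the Hecke--Maass cusp forms on $\PGL(n)$ over $\Q$ that have bounded Laplace eigenvalue and ramify only at a large prime $q$, with a prescribed supercuspidal component of depth zero there. We prove that there exists $\delta=\delta(n)>0$ such that, outside a proportion $O(q^{-\delta})$ of these forms, $L(s,\pi\times\tilde\pi)$ can vanish in the region
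\[
\Re(s)\geq 1-\delta,\qquad |\Im(s)|\leq q^{\delta}
\]
only where $|\zeta(s)|\leq q^{-\delta}$. Given the recent zero-free half-plane for $\zeta(s)$, the region is therefore zero-free, and $L(1,\pi,\Ad)\gg 1/\log\log q$. No case of functoriality or of the Ramanujan conjecture is assumed. The main step is a power-saving asymptotic, on average over $\pi$, for Rankin--Selberg sums of every length exceeding $q^{\epsilon}$. It comes from a transference inequality in the geometry of numbers.
\end{abstract}

\maketitle

\section{Introduction and the main result}

This paper concerns the zeros of the Rankin--Selberg $L$-function that pairs a cusp form with its own dual, as the form varies. Let $n\geq 2$, and let $\mathfrak{F}_n$ denote the set of unitary cuspidal automorphic representations of $\GL_n$ over $\Q$. For $\pi\in\mathfrak{F}_n$, with contragredient $\tilde\pi$ and analytic conductor $C(\pi)$, we write
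\[
L(s,\pi\times\tilde\pi)=\sum_{m=1}^\infty\frac{\lambda_{\pi\times\tilde\pi}(m)}{m^s}=\zeta(s)L(s,\pi,\Ad),\qquad
-\frac{L'}{L}(s,\pi\times\tilde\pi)=\sum_{m=1}^\infty\frac{\Lambda_{\pi\times\tilde\pi}(m)}{m^s}.
\]
The residue $L(1,\pi,\Ad)$ converts between the $L^2$-normalization and the Hecke normalization of a cusp form. Bounding it from below is a basic problem, and it depends on the zeros near $s=1$.

Harcos and Thorner \cite{HT1,HT2} extended the theorems of Siegel and Tatuzawa to the $\GL_1$-twists of an arbitrary $L(s,\pi\times\pi')$. Thorner \cite{Thorner} then showed, for each fixed $\pi'$ and $\epsilon>0$, that
\[
L(\sigma,\pi\times\pi')\neq 0,\qquad \sigma\geq 1-c(n,\pi',\epsilon)C(\pi)^{-\epsilon}.
\]
These arguments compare two convolutions that share a representation, so they do not control an exceptional zero when $\pi'=\tilde\pi$ moves with $\pi$. In that case, Humphries and Thorner \cite{HuT1} (see also \cite{HT2}) proved that $L(\sigma+it,\pi\times\tilde\pi)$ has at most one zero in the region
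\begin{equation}\label{eq:standard}
\sigma\geq 1-c(n)/\log(C(\pi)(|t|+3)).
\end{equation}
For general $n$, the known lower bounds for $L(1,\pi,\Ad)$ are negative powers of $C(\pi)$, following Brumley \cite{Brumley}. The bound $L(1,\pi,\Ad)\gg C(\pi)^{-\epsilon}$ is due to Hoffstein and Lockhart \cite{HL} when $n=2$, and its known extensions to all $n$ assume functoriality \cite{HR}.

In a family, one expects to replace \eqref{eq:standard} by a strip of fixed width for almost all members. This is known for $L(s,\pi)$, and for $L(s,\pi\times\pi')$ with $\pi'$ fixed; see Kowalski--Michel \cite{KM}, Brumley--Thorner--Zaman \cite{BTZ}, Humphries--Thorner \cite{HuT2}, and Blomer--Thorner \cite{BT}. There are two obstacles for $L(s,\pi\times\tilde\pi)$. First, the duality method of \cite{KM,BTZ,HuT2} would need the continuation of $L(s,\Ad\,\pi\times\Ad\,\pi')$. The adjoint lift provides this when $n=2$ \cite{GJ} (see \cite{Gan} for $n=3$), but the lift is not known for $n\geq 4$. Second, trace formulae evaluate moments of short Dirichlet polynomials, whereas detecting a zero of $L(s,\pi\times\tilde\pi)$ requires polynomials as long as the family is large. We know of no earlier result giving a zero-free strip for almost all adjoint $L$-functions in a full family on $\GL_n$ with $n\geq 4$.

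We prove such a result for every $n$. Let $q$ be a prime, and let $\tau$ be a supercuspidal representation of $\PGL_n(\Q_q)$ of depth zero, or equivalently of conductor $q^n$. Fix $\Delta\geq 1$. Let $\cF$ consist of the $\pi\in\mathfrak{F}_n$ with trivial central character such that $\pi_q\cong\tau$, the components $\pi_p$ with $p\neq q$ are unramified, and $\pi_\infty$ is spherical with Laplace eigenvalue at most $\Delta$. Put
\[
Q=q^{n(n-1)/2}.
\]
For $\pi\in\cF$, the conductor of $L(s,\pi\times\tilde\pi)$ is $Q^2$. If $\Delta$ is large in terms of $n$, then $|\cF|\gg Q$; see Remark~\ref{rem:size}. Implied constants may depend on $(n,\Delta,\epsilon)$, but never on $q$ or $\tau$.

\begin{theorem}\label{thm:main}
There exists $\delta=\delta(n)>0$ such that all but $O(Qq^{-\delta})$ of the $\pi\in\cF$ have the following property. Every zero $s$ of $L(s,\pi\times\tilde\pi)$ in the region
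\begin{equation}\label{eq:region}
\Re(s)\geq 1-\delta,\qquad |\Im(s)|\leq q^{\delta}
\end{equation}
satisfies $|\zeta(s)|\leq q^{-\delta}$.
\end{theorem}

The condition on $\zeta(s)$ is natural, since $\zeta(s)$ is expected to divide $L(s,\pi\times\tilde\pi)$. The preprint \cite{OpenAI} proves that
\begin{equation}\label{eq:zeta}
\zeta(s)\neq 0,\qquad \Re(s)>7/8.
\end{equation}
We use \eqref{eq:zeta} only in the next corollary, where any zero-free half-plane would serve equally well.

\begin{corollary}\label{cor:main}
There exists $\delta=\delta(n)>0$ such that the following statements hold for all but $O(Qq^{-\delta})$ of the $\pi\in\cF$.
\begin{enumerate}
\item $L(s,\pi\times\tilde\pi)$ has no zero in the region \eqref{eq:region}.
\item $L(1,\pi,\Ad)\gg 1/\log\log q$.
\item If $2\leq x\leq\exp(q^\delta)$, then $\sum_{m\leq x}\Lambda_{\pi\times\tilde\pi}(m)=x+O(x^{1-\delta}\log q+xq^{-\delta})$.
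\end{enumerate}
\end{corollary}

\begin{remark}
Item (2) is the lower bound that the Riemann hypothesis for $L(s,\pi\times\tilde\pi)$ would give. Item (3) is an asymptotic as soon as $x$ exceeds a fixed power of $\log q$.
\end{remark}

\begin{remark}
We do not rule out the exceptional zero in \eqref{eq:standard} for every individual $\pi$, and we treat only the family $\cF$. The supercuspidal component removes the continuous spectrum from the argument.
\end{remark}

We deduce Theorem~\ref{thm:main} from the following mean value estimate. The convexity bound gives a saving in the Rankin--Selberg problem only for $x>Q^{1+\epsilon}$; here we obtain one for $x>q^{\epsilon}$.

\begin{theorem}\label{thm:mean}
There exists $\delta_0=\delta_0(n)\in(0,1/2)$ such that for all $x\geq 1$ and $\epsilon>0$,
\[
\sum_{\pi\in\cF}\Big|\sum_{m\leq x}\lambda_{\pi\times\tilde\pi}(m)-L(1,\pi,\Ad)x\Big|\ll q^{\epsilon}Qx^{1-\delta_0}.
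\]
\end{theorem}

Our strategy is as follows. The coefficient $\lambda_{\pi\times\tilde\pi}(m)$ is essentially the Fourier coefficient of index $(m,1,\dotsc,1,m)$, which is large at both ends. Unfolding bounds the coefficients at one end by a count of short vectors in a lattice, and those at the other end by a count in the dual lattice. The forms in $\cF$ live on lattices whose consecutive minima have ratios at most about $q$. For these lattices, Lemma~\ref{lem:transfer} bounds one count by the other, after which the Hecke relations merge the two ends. The result is exactly the trivial bound. However, it can be attained only near one corner of the support, where a form is described by its first few Fourier coefficients, and these we can compute. This gives a power saving for $x\leq Q^{1-\epsilon}$. For $x$ close to $Q$, we use quantum ergodicity instead.

Several ingredients have classical models. For $\GL_2$, both the bounding of Fourier coefficients by lattice point counts and the use of multiplicativity to lengthen a Rankin--Selberg sum appear in Iwaniec's book \cite{Iwaniec}. Poincar\'e series of principal level on $\GL_n$ were studied by Assing and Blomer \cite{AB} through Kloosterman sums, which we do not need. Lemma~\ref{lem:QE} follows the usual proof of quantum ergodicity, with averaging operators in place of a flow as in \cite{BLL}. The construction in Lemma~\ref{lem:vector} is a quantitative form of the Gelfand--Kazhdan argument used by Jacquet \cite{Jacquet}.

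Throughout, $c$ and $C$ are positive constants depending only on $n$, small and large respectively. They may change from line to line, as may $\epsilon$. We assume that $q$ is sufficiently large in terms of $(n,\Delta)$. For bounded $q$ the family is finite, so Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are trivial, and Theorem~\ref{thm:mean} follows from Lemma~\ref{lem:convex}.

\section{Properties of $L$-functions and cusp forms}

\subsection{Hecke polynomials}
Let $\cI$ be the set of $\mm=(m_1,\dotsc,m_n)\in\mathbb{N}^n$ with $q\nmid m_1\dotsm m_{n-1}$, and let $\cI_0$ be the subset with $m_n=1$. Put $|\mm|=m_1m_2^2\dotsm m_n^n$. Boldface indices run through $\cI$ unless stated otherwise. There are $O(z^{1/2})$ tuples with $m_2^2\dotsm m_n^n\leq z$, so
\begin{equation}\label{eq:count}
\#\{\mm:|\mm|\leq M,\ m_1\leq M/Y\}\ll MY^{-1/2},\qquad Y\geq 1.
\end{equation}

Let $\mathbb{K}=\prod_{p\neq q}\mathrm{SU}(n)$, with its Haar probability measure. Let $\chi_\mm$ be the irreducible character of $\mathbb{K}$ whose highest weight at $p$ is $\sum_{i<n}\mathrm{ord}_p(m_i)\varpi_i$, where the $\varpi_i$ are the fundamental weights. It does not depend on $m_n$, and complex conjugation reverses $(m_1,\dotsc,m_{n-1})$. A \emph{Hecke polynomial} is a finite linear combination $B$ of the $\chi_\mm$. We write $\|B\|_{\ST}$ for its norm in $L^2(\mathbb{K})$, and $B(\pi)$ for its value at the Satake parameters of $\pi$. Unitarity gives $\bar{B}(\pi)=\bar{B(\pi)}$. The Satake parameters at $p$ have modulus at most $p^{1/2}$ \cite{JS}, so $\chi_\mm(\pi)\ll|\mm|$. Since Schur polynomials are homogeneous, we have
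\begin{equation}\label{eq:product}
\chi_\kk\chi_\el=\sum_{|\mm|=|\kk||\el|}c_{\kk\el}^{\mm}\chi_\mm,\qquad 0\leq c_{\kk\el}^{\mm}\leq\chi_\kk(1)\chi_\el(1)\ll|\mm|^{\epsilon}.
\end{equation}

\subsection{Rankin--Selberg $L$-functions}
The local factor $L(s,\tau\times\tilde\tau)$ equals $(1-q^{-ns})^{-1}$, and the conductor of $\tau\times\tilde\tau$ is $Q^2$ \cite{JPSS,BHK}. By Cauchy's identity,
\begin{equation}\label{eq:cauchy}
\lambda_{\pi\times\tilde\pi}(m)=\sum_{|\mm|=m}|\chi_\mm(\pi)|^2,\qquad\pi\in\cF.
\end{equation}
Let $\lambda_{\Ad}(d)$ and $\mu_{\Ad}(d)$ be the Hecke polynomials giving the Dirichlet coefficients of $L(s,\pi,\Ad)$ and its reciprocal. They are multiplicative in $d$. At $d=p^k$ with $p\neq q$, they are the character of $\mathrm{Sym}^k\Ad$ and $(-1)^k$ times the character of $\wedge^k\Ad$. At powers of $q$, they are constants in $\{0,\pm1\}$.

\begin{lemma}\label{lem:ST}
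If $|\xi(d_1,d_2)|\leq 1$, then
\[
\Big\|\sum_{d_1d_2\leq D}\xi(d_1,d_2)\lambda_{\Ad}(d_1)\mu_{\Ad}(d_2)\Big\|_{\ST}\ll D^{1/2+\epsilon}.
\]
\end{lemma}

\begin{proof}
Each term is $O(D^\epsilon)$ on $\mathbb{K}$. The adjoint character has mean zero, so the terms indexed by $(d_1,d_2)$ and $(d_3,d_4)$ are orthogonal unless $d_1d_2d_3d_4$ is a power of $q$ times a squarefull number. There are $O(D^{1+\epsilon})$ such quadruples.
\end{proof}

\subsection{Convexity}
For $\pi\in\cF$ and $x>0$, put
\[
\ell_\pi=L(1,\pi,\Ad),\qquad X_\pi(x)=\frac{1}{x}\sum_{m\leq x}\lambda_{\pi\times\tilde\pi}(m).
\]

\begin{lemma}\label{lem:convex}
We have $\ell_\pi\ll q^\epsilon$ and $X_\pi(x)\ll q^\epsilon$ for all $x>0$. If $x\geq Q$, then $X_\pi(x)=\ell_\pi+O(q^\epsilon(Q/x)^c)$.
\end{lemma}

\begin{proof}
By \cite[Lemma~3.2]{HT1}, which rests on the work of Li \cite{Li},
\begin{equation}\label{eq:convex}
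\frac{s-1}{s+1}L(s,\pi\times\tilde\pi)\ll\big(Q^2(|t|+3)^{n^2}\big)^{\max(1-\sigma,0)/2+\epsilon},\qquad s=\sigma+it,\quad\sigma\geq 0.
\end{equation}
This bounds $\ell_\pi$, and it bounds $X_\pi(x)\leq x^\epsilon L(1+\epsilon,\pi\times\tilde\pi)$ for $x\leq Q$. For $x\geq Q$, majorize and minorize the sharp cutoff by smooth ones with transitions of length $x/Y$. Shifting the contour to $\Re(s)=1/2$ gives $X_\pi(x)-\ell_\pi\ll q^\epsilon(Y^{-1}+Y^C(Q/x)^{1/2})$. Now choose $Y$ optimally.
\end{proof}

\subsection{Fourier coefficients}
Let $G=\PGL_n(\R)$ and $\Gamma=\PGL_n(\Z)$. We represent elements of $G$ by matrices of determinant $\pm1$, acting on row vectors. Let $N$ be the upper unipotent subgroup, with character $\psi(u)=e(\sum_i u_{i,i+1})$. We write the Iwasawa decomposition as $g=u\,\diag(a_1,\dotsc,a_n)\kappa$.

For $1\leq k\leq n$, let $P_k\subset\GL_k$ be the group of matrices with last row $e_k$, placed in the upper left corner. Let $U_k\subset N$ be the unipotent radical of the parabolic subgroup of type $(k,1,\dotsc,1)$, and let $\kd_k(g)$ be the determinant of $\diag(a_1,\dotsc,a_n)$ acting on its Lie algebra. Put $J_k=P_k(\Z)U_k$, so that $J_1=N$ and $J_n=P_n(\Z)$. We use counting measure on discrete groups and Lebesgue measure on unipotent groups, and we give $\Gamma\bs G$ volume one.

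The representation $\tau$ is compactly induced from the inflation of $\tilde\rho$ to $\PGL_n(\Z_q)$, where $(\rho,V)$ is a unitary irreducible cuspidal representation of $\PGL_n(\FF_q)$. We use the following facts from \cite{Gelfand,Green}. No nonzero vector of $V$ is fixed by the unipotent radical of a proper parabolic subgroup. If a generic character of $N(\FF_q)$ is restricted to $U_k(\FF_q)$, then the corresponding eigenspace in $V$ has dimension
\begin{equation}\label{eq:dim}
(q-1)(q^2-1)\dotsm(q^{k-1}-1)\asymp q^{k(k-1)/2}.
\end{equation}
In particular, $\dim V\asymp Q$. Finally, Green's character formula gives
\begin{equation}\label{eq:green}
\mathrm{tr}\,\rho(\gamma)\ll Q/q,\qquad \gamma\in\PGL_n(\FF_q)-\{1\}.
\end{equation}

Let $\cH$ be the Hilbert space of functions $F\colon G\to V$ such that $F(\gamma g)=\rho(\gamma)F(g)$ for $\gamma\in\Gamma$ and $\int_{\Gamma\bs G}|F|^2<\infty$. Every such function is cuspidal, because $\rho$ is. By strong approximation and multiplicity one, $\cH=\bigoplus_\pi\cH_\pi$ with $\cH_\pi\cong\pi_\infty$. Here $\pi$ runs through the representations that satisfy the conditions defining $\cF$, except for the condition on $\pi_\infty$. A Hecke polynomial $B$ acts on $\cH$ as a Hecke operator, with eigenvalue $B(\pi)$ on $\cH_\pi$. We write $\cS_A$ for the $L^2$-Sobolev norm of order $A$, formed with a fixed basis of the Lie algebra of $G$. Integrals with no specified domain are over $\Gamma\bs G$.

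\begin{remark}\label{rem:size}
Fix a bump function on a small ball that embeds in $\Gamma\bs G/\mathrm{PO}(n)$. Multiplying it by the vectors of $V$ gives a space of dimension $\dim V$ on which the Rayleigh quotient of the Laplacian depends only on $n$. By the min-max principle, $|\cF|\geq\dim V$ once $\Delta$ exceeds this quotient.
\end{remark}

For $\mm\in\cI$, let $a_\mm\in G$ be the positive diagonal matrix with $a_i/a_{i+1}=q/m_i$, and put $\psi_\mm(u)=\psi(a_\mm^{-1}ua_\mm)$. Fix a unit vector $v\in V$ on which $N(\Z)$ acts by $\psi_{(1,\dotsc,1)}$. The $\psi_\mm$-eigenspace is spanned by
\[
v_\mm=\rho(\diag(m_1\dotsm m_{n-1},\dotsc,m_{n-1},1))^{-1}v.
\]
For a continuous $J_n$-equivariant function $\varphi\colon G\to V$, we can therefore define scalar functions $W_\mm\varphi$ by
\begin{equation}\label{eq:Wdef}
\frac{1}{Q}\int_{N(q\Z)\bs N}\varphi(ua_\mm g)\bar{\psi_\mm(u)}\,du=\kd_1(a_\mm)^{1/2}\,W_\mm\varphi(g)\,v_\mm.
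\end{equation}
We abbreviate $W=W_{(1,\dotsc,1)}$. For an even function $\Phi\geq 0$ on $\R^n$, put
\[
E_\Phi(g)=\frac12\sum_{x\in\Z^n-\{0\}}\Phi(xg),\qquad E_\Phi^*(g)=E_\Phi({}^tg^{-1}).
\]
When $\Phi$ is the indicator function of the ball of radius $r$, we write $E_r$ and $E_r^*$.

\begin{lemma}\label{lem:unfold}
For $\varphi$ and $\Phi$ as above,
\begin{equation}\label{eq:U0}
\int_{J_n\bs G}|\varphi(g)|^2\Phi(e_ng)\,dg=\sum_{\mm\in\cI_0}\int_{N\bs G}|W_\mm\varphi(g)|^2\Phi\big((|\mm|/Q)^{1/n}e_ng\big)\,dg.
\end{equation}
If $F\in\cH$ is smooth, then $W_\mm F=W\chi_\mm F$, and
\begin{align}
\label{eq:U}\int|F|^2E_\Phi&=\sum_{\mm}\int_{N\bs G}|W\chi_\mm F(g)|^2\Phi\big((|\mm|/Q)^{1/n}e_ng\big)\,dg,\\
\label{eq:Ustar}\int|F|^2E^*_\Phi&=\sum_{\mm}\int_{N\bs G}|W\bar{\chi}_\mm F(g)|^2\Phi\big((|\mm|/Q)^{1/n}e_1{}^tg^{-1}\big)\,dg.
\end{align}
\end{lemma}

\begin{proof}
Let $\varphi_k$ be the Fourier coefficient of $\varphi$ along $U_k$ with respect to $\psi_\mm$. It depends only on $m_k,\dotsc,m_{n-1}$, it is $P_k(\Z)$-equivariant, and $\varphi_n=\varphi$. For $k\geq2$, expand $\varphi_k$ along the $k$-th column of $N$, which runs through $\R^{k-1}/q\Z^{k-1}$. The frequencies are $\xi/q$ with $\xi\in\Z^{k-1}$. If $q\mid\xi$, the coefficient takes values fixed by the unipotent radical of type $(k-1,n-k+1)$, so it vanishes. Every other $\xi$ is uniquely $m_{k-1}e_{k-1}\gamma$ with $q\nmid m_{k-1}$ and $\gamma\in P_{k-1}(\Z)\bs\GL_{k-1}(\Z)$, and its coefficient is $\rho(\gamma)^{-1}\varphi_{k-1}(\gamma g)$. Parseval's identity gives
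\begin{equation}\label{eq:parseval}
\int_{J_k\bs G}|\varphi_k|^2f=\sum_{m_{k-1}}\int_{J_{k-1}\bs G}|\varphi_{k-1}|^2f
\end{equation}
for every $f\geq 0$ that is left invariant under $\GL_{k-1}(\Z)U_{k-1}$. Iterate this, substitute $g\mapsto a_\mm g$, and note that $e_na_\mm=(|\mm|/Q)^{1/n}e_n$ for $\mm\in\cI_0$. This proves \eqref{eq:U0}.

Now lift $F\in\cH_\pi$ to the adeles. Since $a_\mm\in\PGL_n(\Q)$, the left side of \eqref{eq:Wdef} is the global Whittaker function at the point with archimedean component $g$ and finite components $a_\mm^{-1}$. At $q$, the matrix $a_\mm^{-1}$ differs from $a_{(1,\dotsc,1)}^{-1}$ by the unit in the definition of $v_\mm$. At the other primes we apply Shintani's formula \cite{Shintani}. This yields $W_\mm F=\chi_\mm(\pi)WF$.

The cosets $J_n\bs\Gamma$ correspond to primitive vectors up to sign. Hence \eqref{eq:U} follows from \eqref{eq:U0} by writing each nonzero vector as $m_n$ times a primitive one. The same argument, expanding along rows from the top, gives \eqref{eq:Ustar} after reversing $(m_1,\dotsc,m_{n-1})$.
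\end{proof}

\subsection{Test vectors}
Let $\pi\in\cF$, and let $\phi\in\cH_\pi$ be a smooth unit vector. Below, $h$ runs through $\GL_{n-1}(\R)$ modulo its upper unipotent subgroup. The integral $\|W\phi\|_{\cK}^2=\int|W\phi(h)|^2\,dh$ converges and is invariant under $G$ \cite{JS,Baruch}. Let $\nu_\phi$ be the probability measure proportional to $|W\phi(h)|^2\,dh$.

Let $\Omega$ be a symmetric subset of the unit sphere of positive measure, and let $\Phi$ be the indicator function of
\begin{equation}\label{eq:cone}
\{x\in\R^n:0<|x|\leq(M/Q)^{1/n},\ x/|x|\in\Omega\}.
\end{equation}
The measure on $N\bs G$ is $|\det h|^{-1}\,dh\,d\kappa$, and $|e_ng|=|\det h|^{-1/n}$ for $g=h\kappa$. So \eqref{eq:cauchy} and \eqref{eq:U} give
\[
\int|\phi|^2E_\Phi=M\int_{e_n\kappa\in\Omega}\int X_\pi(M|\det h|)\,|W\phi(h\kappa)|^2\,dh\,d\kappa.
\]
By Siegel's mean value theorem, $E_\Phi$ has mean $\bar{E}_\Phi=\frac12\int_{\R^n}\Phi$. Take $\Omega$ to be the whole sphere and let $M\to\infty$. Then $E_\Phi/\bar{E}_\Phi\to1$, dominated by a multiple of $1+E_1$, and Lemma~\ref{lem:convex} gives
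\begin{equation}\label{eq:norm}
\|W\phi\|_{\cK}^2=c_n/(Q\ell_\pi)
\end{equation}
for a constant $c_n>0$. With this constant inserted, the preceding formula reads
\begin{equation}\label{eq:coneformula}
\ell_\pi\int|\phi|^2\frac{E_\Phi}{\bar{E}_\Phi}=\mathop{\mathrm{average}}_{e_n\kappa\in\Omega}\int X_\pi(M|\det h|)\,d\nu_{\kappa\phi}(h),
\end{equation}
where $\kappa\phi$ is the right translate. In particular,
\begin{equation}\label{eq:tail}
\ell_\pi\int|\phi|^2E_r\ll q^\epsilon r^n,\qquad r>0.
\end{equation}

\begin{lemma}\label{lem:vector}
There is a neighborhood $\cO$ of the identity in $G$, depending only on $(n,\Delta)$, such that the following statements hold for all $\pi\in\cF$.
\begin{enumerate}
\item Some smooth unit vector $\phi^\circ\in\cH_\pi$ satisfies $\cS_1(\phi^\circ)\ll1$ and $\Re(W\phi^\circ)\gg(Q\ell_\pi)^{-1/2}$ on $\cO$.
\item For each $Y\geq1$, some smooth unit vector $\phi\in\cH_\pi$ satisfies $\cS_1(\phi)\ll Y^C$, with $\nu_\phi$ supported where $|\det h|=1+O(1/Y)$.
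\end{enumerate}
\end{lemma}

\begin{proof}
The Whittaker function of the spherical vector is a multiple of the completed Jacquet function $\mathcal{W}_z(g)$, which is jointly continuous in $g$ and the Langlands parameter $z$. By \cite{LRS}, $z$ lies in a fixed compact set on which $|\Re(z_i)|<1/2$. By Stade's formula \cite{Stade}, $\|\mathcal{W}_z\|_{\cK}^2$ is a constant times $\prod_{i,j}\Gamma_\R(1+z_i+\bar{z}_j)$, so it is $\asymp1$ on this set. In particular, each $\mathcal{W}_z$ is nonzero somewhere. By compactness and \eqref{eq:norm}, item (1) holds for a unimodular multiple of one of finitely many fixed translates of the spherical vector.

For item (2), let $x_k(\xi)\in\GL_k(\R)$ be the identity matrix with its last row replaced by $\xi$. Fix nonnegative bump functions $\beta_k$ on $\R^k$ supported very close to $e_k$, and put $\alpha_k(\xi)=\beta_k(e_k+Y(\xi-e_k))$. Let $u(y)\in P_{k+1}(\R)$ be the unipotent matrix with last column $(y,1)$. Define $A_k$ on $P_k(\R)$ by $A_1=1$ and
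\[
A_{k+1}(u(y)\,p\,x_k(\xi))=e(y_k)A_k(p)\alpha_k(\xi),\qquad p\in P_k(\R),
\]
extended by zero. We claim that there is a Schwartz density $f_k$ on $P_k(\R)$, each of whose seminorms is polynomially bounded in $Y$, such that
\begin{equation}\label{eq:rankone}
\int_{P_k(\R)}\mathcal{W}(pp')f_k(p')\,dp'=A_k(p)\int\mathcal{W}(x_1(\eta_1)\dotsm x_{k-1}(\eta_{k-1}))\prod_{i<k}\beta_i(\eta_i)\,d\eta_i
\end{equation}
for every bounded continuous $\mathcal{W}$ that transforms on the left by $\psi$.

This is trivial for $k=1$. Given $f_k$, let $f(\xi,h)\,dh$ be the image of $\alpha_k(\xi)f_k(p')\beta_k(\eta)\,dp'\,d\eta$ under the open embedding $(p',\eta)\mapsto x_k(\xi)^{-1}p'x_k(\eta)$ into $\GL_k(\R)$. Since $\xi$ and $\eta$ stay near $e_k$, the function $f$ is Schwartz in $(\xi,h)$ with polynomially bounded seminorms. The same holds for the density
\[
f_{k+1}(u(y)h)=\int_{\R^k}f(\xi,h)e(-\xi y)\,d\xi
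\]
with respect to $dy\,dh$. For $h_0\in\GL_k(\R)$ with last row $\xi$, we have $\mathcal{W}(h_0u(y)h)=e(\xi y)\mathcal{W}(h_0h)$. By Fourier inversion, the left side of \eqref{eq:rankone} at $h_0$ becomes $\int\mathcal{W}(h_0h)f(\xi,h)\,dh$. This vanishes unless $h_0=p\,x_k(\xi)$ with $\xi$ near $e_k$, in which case it equals
\[
\alpha_k(\xi)\iint\mathcal{W}(pp'x_k(\eta))f_k(p')\beta_k(\eta)\,dp'\,d\eta.
\]
The claim follows by induction.

Let $\phi'$ be the vector obtained by applying $f_n$ to $\phi^\circ$. Then $\cS_1(\phi')\ll Y^C$. By \eqref{eq:rankone} and item (1), the restriction of $W\phi'$ to $P_n(\R)$ is $A_n$ times a scalar of modulus $\gg(Q\ell_\pi)^{-1/2}$. Hence $\|\phi'\|\gg Y^{-C}$ by \eqref{eq:norm}, and $\phi=\phi'/\|\phi'\|$ has the required properties.
\end{proof}

\section{Geometry-of-numbers arguments}

The aim of this section is to prove Lemmata~\ref{lem:twosided} and \ref{lem:off}. Both come from the transference inequality in Lemma~\ref{lem:transfer}.

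\subsection{Successive minima}
Let $\mu_1\leq\dotsb\leq\mu_n$ be the successive minima of the lattice $\Z^ng$, and let $\mu_i^*$ be those of its dual. We use the standard relations (see \cite{Cassels})
\begin{equation}\label{eq:minkowski}
\mu_1\dotsm\mu_n\asymp1,\qquad\mu_n\geq1,\qquad\mu_i^*\asymp\frac{1}{\mu_{n+1-i}},\qquad1+E_r\asymp\max_{0\leq k\leq n}\frac{r^k}{\mu_1\dotsm\mu_k}.
\end{equation}
On a Siegel set, $\mu_i\asymp a_{n+1-i}$.

We call $F\in\cH$ \emph{tame} if $\cS_A(F)\ll_Aq^{C}$ for all $A$, with $C$ independent of $A$. Tameness is preserved by $\chi_\mm$ and $\bar{\chi}_\mm$ for $|\mm|\leq Q$. We call a quantity \emph{negligible} if it is $O_A(q^{-A})$ for all $A$.

\begin{lemma}\label{lem:decay}
Let $F$ be tame, and let $r\leq q^C$.
\begin{enumerate}
\item The set where $\mu_{i+1}>q^{1+\epsilon}\mu_i$ for some $i$ contributes negligibly to $\int|F|^2(1+E_r+E_r^*)$.
\item In \eqref{eq:U} and \eqref{eq:Ustar} for $E_r$ and $E_r^*$, the terms with $|\mm|>q^\epsilon Qr^n$ contribute negligibly, even when weighted by $|\mm|$.
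\end{enumerate}
\end{lemma}

\begin{proof}
Consider the part of a Siegel set where $a_j/a_{j+1}\geq H$. Along the unipotent radical of type $(j,n-j)$, the function $F$ has period $q$ and mean zero, while the norms of $F$ and its right derivatives have period $1$. A coordinate derivative along this radical is the right derivative by an element of the Lie algebra of norm $O(1/H)$. By Wirtinger's inequality, the integral of $|F|^2$ over this part is $\ll_A(q/H)^{2A}\cS_A(F)^2$. If the largest ratio $\mu_{i+1}/\mu_i$ is $\asymp H$, then $E_r+E_r^*\ll(qH)^C$. A dyadic sum over $H\gg q^{1+\epsilon}$ proves item (1).

For $g=ua\kappa$, the right derivative by $\kappa^{-1}E_{i,i+1}\kappa$ multiplies a Whittaker function at $g$ by $2\pi\sqrt{-1}\,a_i/a_{i+1}$. Since $a_n^{-n}=\prod_i(a_i/a_{i+1})^i$, it follows that
\[
|W\chi_\mm F(g)|\ll_A|e_ng|^A\sum_D|W\chi_\mm DF(g)|,
\]
where $D$ runs through a finite set of differential operators depending on $A$. The terms in item (2) are supported where $|e_ng|\leq q^{-\epsilon/n}$ and $|\mm|\leq Qr^n|e_ng|^{-n}$. So item (2) for $E_r$ follows from \eqref{eq:U} applied to each $DF$, because $\int|DF|^2E_r\ll q^C$ by item (1). The case of $E_r^*$ is the same.
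\end{proof}

\begin{lemma}\label{lem:transfer}
Let $T\geq2$, $r_0=T^{-(n-1)/2}$, $r_0\leq r<1$, and $\Theta=\min(T,1/r)$. There exists $r'\ll T^n$, depending only on $(n,T,r)$, with the following property. If $\mu_{i+1}\leq T\mu_i$ for all $i$, then $\mu_1\gg r_0$, and
\begin{align}
\label{eq:T1}E_r&\ll E^*_{r'},\\
\label{eq:T2}E_r&\ll\Theta^{-1}E^*_{r'}\qquad\text{if }\mu_2\leq r,\\
\label{eq:T3}E^*_{r'r/r_0}&\ll(r/r_0)^n\big(\Theta^{-1}+(r_0/\mu_1)^{1/n}\big).
\end{align}
\end{lemma}

\begin{proof}
Define $d_0,\dotsc,d_n$ by
\[
\mu_1\dotsm\mu_k=(\mu_1\dotsm\mu_n)^{k/n}\,T^{d_k-k(n-k)/2}.
\]
Then $d_0=d_n=0$, and the hypothesis says that $k\mapsto d_k$ is concave. Hence $d_k\geq d_1/n\geq0$ for $0<k<n$. Also, $\mu_1\asymp r_0T^{d_1}$.

Write $r=r_0T^{m/n}$, so that $0\leq m<\binom n2$. Choose $j\in\{1,\dotsc,n-1\}$ with $\binom j2\leq m<\binom{j+1}2$, and define $u\in[j-1,j)$ by
\[
m=ju-\binom j2=\sum_{l=0}^{j-1}(u-l).
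\]
If $j\leq n-2$, then $n-1-u\geq1$. If $j=n-1$, then $n-1-u=(\binom n2-m)/(n-1)$. In both cases,
\begin{equation}\label{eq:gain}
T^{n-1-u}\geq\Theta.
\end{equation}
We take $r'=Cr_0T^{u-m/n}$. Put
\[
f_k=\frac{km}{n}-\binom k2-d_k,\qquad f_i^*(t)=it-\binom i2-d_{n-i}.
\]
By \eqref{eq:minkowski}, we have $1+E_r\asymp\max_kT^{f_k}$ and $1+E^*_{r_0T^t}\asymp\max_iT^{f_i^*(t)}$.

To prove \eqref{eq:T1} and \eqref{eq:T2}, we may assume that $E_r\geq1$. Let $k$ be the number of minima not exceeding $r$. Then $1\leq k\leq n-1$ and $T^{f_k}\asymp E_r$. If $k\leq n-j$, concavity gives $d_{n-j}/(n-j)\leq d_k/k$, whence
\[
f_j^*\Big(u-\frac mn\Big)=(n-j)\frac mn-d_{n-j}\geq\frac{n-j}{k}\left(f_k+\binom k2\right).
\]
If $k>n-j$, we put $i=n-k<j$ and find that
\[
f_i^*\Big(u-\frac mn\Big)-f_k=\binom k2-\sum_{l=i}^{j-1}(u-l)=\sum_{l=i}^{n-2}(n-1-l)-\sum_{l=i}^{j-1}(u-l)\geq n-1-u.
\]
Thus, in both cases, some $i\geq1$ has $T^{f_i^*(u-m/n)}\gg E_r$, and even $\gg\Theta E_r$ when $k\geq2$. If the constant $C$ in $r'$ is large enough, then $E^*_{r'}\geq1$, and \eqref{eq:T1} and \eqref{eq:T2} follow.

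The sum $\sum_{l<i}(u-l)$ is largest for $i=j$, where it equals $m$. Therefore $f_i^*(u)\leq m-d_1/n$ for $0<i<n$, and $f_n^*(u)\leq m-(n-1-u)$. Since $E^*$ omits the zero vector, we have $E^*_{r'r/r_0}\ll\max_{i\geq1}T^{f_i^*(u)}$. Together with \eqref{eq:gain}, this proves \eqref{eq:T3}.
\end{proof}

\subsection{An application of Lemma~\ref{lem:transfer}}

\begin{lemma}\label{lem:twosided}
Let $F$ be tame, $r<1$, $1\leq M\leq Qr^n$, and $\Theta=\min(q,1/r)$. Up to negligible errors, we have for every $Z\geq1$ that
\begin{align}
\label{eq:two1}\sum_{|\mm|\leq M}\int|\bar{\chi}_\mm F|^2E_r&\ll q^\epsilon Qr^n\Big((\Theta^{-1}+Z^{-1/n})\|F\|^2+\int_{\mu_1\leq ZQ^{-1/n}}|F|^2\Big),\\
\label{eq:two2}\sum_{|\mm|\leq M}\int_{\mu_2\leq r}|\bar{\chi}_\mm F|^2E_r&\ll q^\epsilon Qr^n\Theta^{-1}\|F\|^2.
\end{align}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:transfer} with $T=q^{1+\epsilon}$. By Lemma~\ref{lem:decay}(1), the lattices that fail its hypothesis can be ignored. By \eqref{eq:T1} and \eqref{eq:T2}, the two left sides are $O(\Sigma)$ and $O(\Sigma/\Theta)$, where
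\[
\Sigma=\sum_{|\kk|\leq M}\int|\bar{\chi}_\kk F|^2E^*_{r'}.
\]
Expand each integral by \eqref{eq:Ustar}, with summation variable $\el$. By \eqref{eq:product}, the Cauchy--Schwarz inequality, and the divisor bound,
\[
\Sigma\ll\sum_\mm|\mm|^\epsilon\int_{(|\mm|/Q)^{1/n}|e_1{}^tg^{-1}|\leq r'M^{1/n}}|W\bar{\chi}_\mm F(g)|^2\,dg,
\]
the integrals being over subsets of $N\bs G$. Lemma~\ref{lem:decay}(2) lets us replace $|\mm|^\epsilon$ by $q^\epsilon$. Since $M^{1/n}\leq r/r_0$, a second use of \eqref{eq:Ustar} gives $\Sigma\ll q^\epsilon\int|F|^2E^*_{r'r/r_0}$, up to a negligible error. Now insert \eqref{eq:T3}, noting that $r_0=Q^{-1/n}q^{-\epsilon(n-1)/2}$ and $\mu_1\gg r_0$.
\end{proof}

\subsection{Poincar\'e series}
Fix a nonzero bump function $f\geq0$ supported in $\cO$, and put $w(g)=\int_Nf(ug)\bar{\psi(u)}\,du$. We may assume that $|e_ng|\leq2$ on the support of $w$. Define $w_\mm\colon G\to V$ by $w_\mm(a_\mm g)=\kd_1(a_\mm)^{1/2}w(g)v_\mm$, and form the locally finite sums
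\[
\varphi_{\mm,k}(g)=\sum_{\gamma\in(N\cap P_k(\Z))\bs P_k(\Z)}\rho(\gamma)^{-1}w_\mm(\gamma g),\qquad
\cP_\mm(g)=\sum_{\gamma\in J_n\bs\Gamma}\rho(\gamma)^{-1}\varphi_\mm(\gamma g),
\]
where $\varphi_\mm=\varphi_{\mm,n}$. These sums reverse the expansion in the proof of Lemma~\ref{lem:unfold}. Thus $\varphi_{\mm,k}$ is the Fourier coefficient of $\varphi_\mm$ along $U_k$, and
\begin{equation}\label{eq:delta}
W_\el\varphi_\mm=\begin{cases}w&\text{if }\chi_\el=\chi_\mm,\\0&\text{otherwise.}\end{cases}
\end{equation}
Put $\cP=\cP_{(1,\dotsc,1)}$. Unfolding gives
\begin{equation}\label{eq:pairing}
\langle F,\cP_\mm\rangle=\int_{N\bs G}(W\chi_\mm F)\,\bar{w},\qquad\text{hence}\qquad\cP_\mm=\bar{\chi}_\mm\cP.
\end{equation}
By Lemmata~\ref{lem:convex} and \ref{lem:vector}(1), the projection of $\cP$ to $\cH_\pi$ has squared norm $\gg q^{-\epsilon}/Q$ for $\pi\in\cF$. So every Hecke polynomial $B$ satisfies
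\begin{equation}\label{eq:spectral}
\sum_{\pi\in\cF}|B(\pi)|^2\ll q^\epsilon Q\|B\cP\|^2.
\end{equation}

Call $B$ \emph{short} if it involves only characters $\chi_\mm$ with $m_1,\dotsc,m_{n-1}\leq q^{1/2}$. For such $\mm$, the ratios $a_i/a_{i+1}$ are $\gg q^{1/2}$ on the support of $w_\mm$. Hence $\pm e_ng$ are the only shortest vectors of $\Z^ng$ on the support of $\varphi_\mm$. The translates under $J_n\bs\Gamma$ then have disjoint supports, and \eqref{eq:U0} and \eqref{eq:delta} give $\|B\cP\|=\|B\|_{\ST}\|w\|$. Consequently,
\begin{equation}\label{eq:short}
\sum_{\pi\in\cF}|B(\pi)|^2\ll q^\epsilon Q\|B\|_{\ST}^2\quad\text{for short $B$,}\qquad\text{and}\qquad|\cF|\ll q^\epsilon Q.
\end{equation}
The same argument applied to the derivatives of $w$ shows that $\cP$ is tame.

For larger $\mm$, the translates overlap. The next lemma shows that the overlap is small on average.

\begin{lemma}\label{lem:off}
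Let $1\leq M\leq Q$, $R=(M/Q)^{1/n}$, $\Theta=\min(q,1/R)$, and $2\leq Z\leq\Theta^{1/2}$. Then
\[
\sum_{|\mm|\leq M}\int_{\substack{g\in J_n\bs G\\|e_ng|\leq ZR}}|\cP_\mm-\varphi_\mm|^2\ll q^\epsilon MZ^n\Theta^{-c}.
\]
\end{lemma}

\begin{proof}
Put $r=ZR$. Since $\varphi_\mm$ is supported where $|e_ng|\leq r$, the integrand vanishes unless $\mu_2\leq r$. On that set, $\cP_\mm=\bar{\chi}_\mm\cP$ contributes $O(q^\epsilon MZ^n\Theta^{-1/2})$ by \eqref{eq:two2}. It remains to prove that
\begin{equation}\label{eq:goal}
\sum_{|\mm|\leq M}\int_{\substack{g\in J_n\bs G\\\mu_2\leq r}}|\varphi_\mm|^2\ll M\Theta^{-c}.
\end{equation}

Let $Y$ be a small power of $\Theta$. The terms with $m_1\leq M/Y$ contribute $O(MY^{-1/2})$ by \eqref{eq:count}. We divide the others into $O(Y)$ classes. In each class, $m_2,\dotsc,m_n$ are fixed with $m_2^2\dotsm m_n^n\leq Y$, and $m_1\in[M_1,2M_1)$ for some $M/Y\leq M_1\leq M$. Fix one class. Let $\alpha_1,\dotsc,\alpha_n$ be the entries of $a_\mm$ for one of its members, and put $\beta_k=(\alpha_1\dotsm\alpha_k)^{1/k}$. Then
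\begin{equation}\label{eq:alphabeta}
\alpha_1=\beta_1,\qquad\alpha_2\geq\dotsb\geq\alpha_n,\qquad q^{k(k-1)/2}(\alpha_k/\beta_k)^k=\prod_{i<k}m_i^i\ll M_1Y.
\end{equation}

Let $\cL_k$ be the projection of $\Z^ng$ orthogonal to the last $n-k$ rows of $g$. The $k$-th row projects to a primitive vector of $\cL_k$ of length $a_k$, which we call marked. Projecting along it gives $\cL_{k-1}$. Consider the measure
\[
\omega_k=\sum_{m_1}|\varphi_{\mm,k}|^2\,dg\qquad\text{on }J_k\bs G.
\]
Its mass is $O(M_1)$, and $a_i\asymp\alpha_i$ for $i\geq k$ on its support. By \eqref{eq:parseval}, any condition on $\cL_{k-1}$ has the same mass under $\omega_k$ as under $\omega_{k-1}$. We show by induction on $k\leq n-1$ that
\begin{equation}\label{eq:induct}
\omega_k\{\mu_1(\cL_k)\leq\eta\min(\alpha_k,\beta_k)\}\ll M_1Y\eta^c,\qquad\eta>0.
\end{equation}
We may assume that $\eta$ is small. A nonzero vector of the length in question is then not a multiple of the marked vector. This settles $k=1$. Let $k\geq2$.

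\emph{Case 1:} $\alpha_k\leq\beta_k$. Then $\beta_{k-1}\geq\beta_k$, so $\min(\alpha_{k-1},\beta_{k-1})\geq\alpha_k$ by \eqref{eq:alphabeta}. The short vector projects to a nonzero vector of $\cL_{k-1}$, and \eqref{eq:induct} follows from the induction hypothesis.

\emph{Case 2:} $\alpha_k>\beta_k$. Then $\beta_{k-1}<\alpha_k$, so $\min(\alpha_{k-1},\beta_{k-1})=\beta_{k-1}$. Let $H\geq2$. By the induction hypothesis, we may restrict to $\mu_1(\cL_{k-1})\geq\beta_{k-1}/H$ at a cost of $O(M_1YH^{-c})$. All minima of $\cL_{k-1}$ are then within a factor $O(H^C)$ of $\beta_{k-1}$.

On this set, only $O(H^C)$ elements of $P_k(\Z)$ act on $\cL_k$ with bounded operator norm. Indeed, there are $O(H^C)$ possibilities for the induced map on $\cL_{k-1}$. Two elements inducing the same map differ by a homomorphism of bounded norm from $\cL_{k-1}$ to the multiples of the marked vector, and there are $O(H^C)$ of these because $\beta_{k-1}<\alpha_k$. It follows that for a fixed compact set $\mathcal{C}\subset G$, the volume of $J_k\cap g\mathcal{C}g^{-1}$ is $O(H^C\kd_k(g))$.

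As $m_1$ varies, the functions $\varphi_{\mm,k}$ are orthogonal on $J_k\bs G$ and have bounded norm. The same holds for each of their right derivatives. Sobolev's inequality on a neighborhood of $g$ therefore gives
\[
\Big|\sum_{m_1}\xi_{m_1}\varphi_{\mm,k}(g)\Big|^2\ll H^C\kd_k(g)\sum_{m_1}|\xi_{m_1}|^2
\]
for all coefficients $\xi_{m_1}$. These functions take values in one eigenspace of $U_k(\FF_q)$. By duality and \eqref{eq:dim}, we obtain
\[
\omega_k\ll q^{k(k-1)/2}H^C\kd_k(g)\,dg
\]
on the set under consideration. By Siegel's mean value theorem in rank $k$, the region where $a_i\asymp\alpha_i$ for $i\geq k$ has volume $O((\alpha_k/\beta_k)^k)$ with respect to $\kd_k(g)\,dg$.

Now fix $\cL_{k-1}$, and let the $k$-th column of the unipotent part of $g$ run through $(\R/\Z)^{k-1}$. The lattice $\cL_{k-1}$ has $O((\eta\beta_kH/\beta_{k-1})^{k-1})$ nonzero vectors of length at most $\eta\beta_k$. Each lifts to a vector of $\cL_k$ of length at most $\eta\beta_k$ for a proportion $O(\eta\beta_k/\alpha_k)$ of the columns. The product of these two bounds is $O(\eta^kH^{k-1})$. By \eqref{eq:alphabeta}, the left side of \eqref{eq:induct} is $\ll M_1Y(H^{-c}+H^C\eta)$. Taking $H$ to be a small power of $1/\eta$ completes the induction.

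Finally, $R/Y\leq\alpha_n\leq1$, so $\beta_{n-1}\geq1$. If $n\geq3$, then $\alpha_{n-1}\geq qR/Y^2$. Hence $\min(\alpha_{n-1},\beta_{n-1})\geq R\Theta/Y^2$ for every $n\geq2$. The condition $\mu_2\leq r$ implies $\mu_1(\cL_{n-1})\leq r$. Applying \eqref{eq:induct} with $k=n-1$ and $\eta=Y^2\Theta^{-1/2}$, we find that the left side of \eqref{eq:goal} is
\[
\ll MY^{-1/2}+MY^2(Y^2\Theta^{-1/2})^c.
\]
This proves \eqref{eq:goal} when $Y$ is a small enough power of $\Theta$.
\end{proof}

\section{Key propositions}

Theorem~\ref{thm:mean} rests on two propositions. The first gives a saving for sums shorter than $Q$ by a power of $q$.

\begin{proposition}\label{prop:short}
Let $1\leq M\leq Q$ and $\Theta=\min(q,(Q/M)^{1/n})$. If $B=\sum_{|\mm|\leq M}\xi_\mm|\chi_\mm|^2$ with $|\xi_\mm|\leq1$, then
\[
\sum_{\pi\in\cF}|B(\pi)|^2\ll q^\epsilon Q\big(M^2\Theta^{-c}+M\|B\|_{\ST}\big).
\]
\end{proposition}

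The second covers the lengths between those in Proposition~\ref{prop:short} and Lemma~\ref{lem:convex}.

\begin{proposition}\label{prop:edge}
There exists $\eta=\eta(n)\in(0,1)$ such that
\[
\sum_{\pi\in\cF}|X_\pi(M)-\ell_\pi|\ll Qq^{-\eta/2},\qquad Qq^{-\eta}\leq M\leq Qq^{\eta}.
\]
\end{proposition}

We prove both after the following lemma, which is needed for Proposition~\ref{prop:edge}.

\begin{lemma}\label{lem:QE}
Let $H\geq2$. Let $\Psi\colon\Gamma\bs G\to[-1,1]$ be measurable, with mean zero and with support in $\mu_1\geq1/H$. For each $\pi\in\cF$, let $\phi_\pi\in\cH_\pi$ be a unit vector with $\cS_1(\phi_\pi)\leq H$. Then
\[
\sum_{\pi\in\cF}\Big|\int\Psi|\phi_\pi|^2\Big|\ll QH^Cq^{-c}.
\]
\end{lemma}

\begin{proof}
Let $D$ be a small power of $q$, and let $\theta$ be a small negative power of $D$. By \eqref{eq:short}, we may assume that $H\leq D$. Let $\mathsf{R}$ be right convolution with a smooth probability density on $G$ of size $O(\theta^{-C})$, supported within $\theta$ of the identity. Then $\|\mathsf{R}\phi_\pi-\phi_\pi\|\ll\theta H$.

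Let $\mathscr{P}$ be the set of primes in $[D,2D]$, and write $\chi_p=\chi_{(p,1,\dotsc,1)}$. Put
\[
\mathcal{A}=\frac{1}{|\mathscr{P}|}\sum_{p\in\mathscr{P}}|\chi_p|^2,\qquad\mathcal{D}=\frac{1}{|\mathscr{P}|}\sum_{p\in\mathscr{P}}\bar{\chi}_p\mathsf{R}^*\Psi\mathsf{R}\chi_p.
\]
The Hecke polynomial $\mathcal{A}-1$ is short, and $\|\mathcal{A}-1\|_{\ST}^2=1/|\mathscr{P}|$. By \eqref{eq:short}, we have $\mathcal{A}(\pi)\geq1/2$ with $O(q^\epsilon Q/D)$ exceptions. Since the $\phi_\pi$ are orthonormal,
\begin{equation}\label{eq:HS}
\sum_{\pi\in\cF}\mathcal{A}(\pi)^2\Big|\int\Psi|\mathsf{R}\phi_\pi|^2\Big|^2\leq\|\mathcal{D}\|_{\mathrm{HS}}^2=\frac{1}{|\mathscr{P}|^2}\sum_{p,p'}\iint\Psi(g)\Psi(g')\|K_{p,p'}(g,g')\|_{\mathrm{HS}}^2\,dg\,dg'.
\end{equation}
Here $K_{p,p'}$ is the kernel of $\mathsf{R}\mathsf{R}^*\chi_p\bar{\chi}_{p'}$, namely
\[
K_{p,p'}(g,g')=\sum_{\alpha\in\PGL_n(\Z[1/pp'])}b(\alpha)\rho(\alpha)^{-1}k(g^{-1}\alpha^{-1}g').
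\]
The function $k\geq0$ is the convolution kernel of $\mathsf{R}\mathsf{R}^*$, and $b\geq0$ is the bi-$\Gamma$-invariant function that defines $\chi_p\bar{\chi}_{p'}$. The function $b$ equals $(pp')^{-(n-1)/2}$ on a double coset of degree $\asymp(pp')^{n-1}$. It vanishes elsewhere, except that it is $\asymp1$ on $\Gamma$ when $p=p'$.

Open the square in \eqref{eq:HS} as a sum over pairs $(\alpha,\alpha')$. We may take $g$ and $g'$ in a Siegel set, so that their entries are $O(D^C)$. There are then $O(D^C)$ contributing pairs. If $\alpha\neq\alpha'$, then $\alpha'\alpha^{-1}$ is represented by a nonscalar integer matrix with entries $O(D^C)$. This matrix remains nonscalar modulo $q$. By \eqref{eq:green}, such pairs contribute $O(\theta^{-C}D^CQ/q)$.

The pairs with $\alpha=\alpha'$ give $(\dim V)\langle\mathbb{T}\Psi',\Psi\rangle$, where $\Psi'$ is the right convolution of $\Psi$ with $k^2$, and
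\[
\mathbb{T}\Psi'(g)=\sum_{\alpha\in\Gamma\bs\PGL_n(\Z[1/pp'])}b(\alpha)^2\Psi'(\alpha g).
\]
The function $\Psi'$ has mean zero and norm $O(\theta^{-C})$, and $\mathbb{T}$ has norm $O(1)$. If $p\neq p'$, then $\mathbb{T}$ is a bounded multiple of a product of averaging Hecke operators at $p$ and $p'$. These have norm $O(D^{-c})$ on functions of mean zero \cite{COU}. So \eqref{eq:HS} is $O(Q\theta^{-C}D^{-c})$, provided that $D$ is a small enough power of $q$. By the Cauchy--Schwarz inequality and \eqref{eq:short}, the sum in the lemma is
\[
\ll q^\epsilon Q(D^{-1}+\theta H+\theta^{-C}D^{-c}).
\]
A suitable choice of $\theta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
If $\Theta$ is bounded, the claim follows from Lemma~\ref{lem:convex} and \eqref{eq:short}. So assume that $\Theta$ is large. Let $R=(M/Q)^{1/n}$ and $2\leq Z\leq\Theta^{1/2}$. The function $F=B\cP$ is tame, and by \eqref{eq:spectral} it suffices to bound $\|F\|^2$. We suppress negligible errors.

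By \eqref{eq:pairing},
\[
\|F\|^2=\sum_{|\mm|\leq M}\bar{\xi}_\mm\langle\bar{\chi}_\mm F,\cP_\mm\rangle.
\]
Keeping a single term of \eqref{eq:U}, we see from \eqref{eq:pairing} that $|\langle F',\cP_\mm\rangle|^2\ll\int|F'|^2E_{2R}$ for all smooth $F'\in\cH$ and $|\mm|\leq M$. The Cauchy--Schwarz inequality and \eqref{eq:two1} now yield
\begin{equation}\label{eq:F4}
\|F\|^4\ll q^\epsilon M^2(Z^{-1/n}\|F\|^2+\mathfrak{M}),\qquad\mathfrak{M}=\int_{\mu_1\leq ZQ^{-1/n}}|F|^2.
\end{equation}

By \eqref{eq:U0} and Lemma~\ref{lem:decay}(2),
\[
\mathfrak{M}\ll\sum_{\substack{\kk\in\cI_0\\|\kk|\leq q^\epsilon Z^n}}\int_{\substack{g\in N\bs G\\|\kk|^{1/n}|e_ng|\leq Z}}|W\chi_\kk F(g)|^2\,dg.
\]
Using \eqref{eq:product}, \eqref{eq:delta}, and \eqref{eq:pairing}, we write
\[
W\chi_\kk F=\sum_{|\mm|\leq M}\xi_\mm\sum_\el c_{\kk\mm}^\el W_\el\cP_\mm=w\int_{\mathbb{K}}B\chi_\kk+\sum_{|\mm|\leq M}\xi_\mm\sum_\el c_{\kk\mm}^\el W_\el(\cP_\mm-\varphi_\mm).
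\]
By Bessel's inequality on $\mathbb{K}$, the first term contributes $O(\|B\|_{\ST}^2)$ to $\mathfrak{M}$. In the second term we have $|\el|\leq|\kk|M$, so $(|\el|/Q)^{1/n}|e_ng|\leq ZR$ throughout the domain of integration. By \eqref{eq:U0}, the Cauchy--Schwarz inequality, and Lemma~\ref{lem:off}, this term contributes $O(q^\epsilon M^2Z^n\Theta^{-c})$ for each $\kk$. Therefore,
\[
\mathfrak{M}\ll\|B\|_{\ST}^2+q^\epsilon M^2Z^{2n}\Theta^{-c}.
\]
Inserting this into \eqref{eq:F4}, we conclude that
\[
\|F\|^2\ll q^\epsilon\big(M^2Z^{-1/n}+M^2Z^n\Theta^{-c}+M\|B\|_{\ST}\big).
\]
The proposition follows on taking $Z$ to be a small power of $\Theta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:edge}]
Put $Y=q^\eta$, and let $\phi_\pi$ be the vector in Lemma~\ref{lem:vector}(2). The constants $c$ and $C$ below do not depend on $\eta$. Let $Q/(2Y)\leq M\leq2QY$, and put
\[
I_\pi(M)=\int X_\pi(M|\det h|)\,d\nu_{\phi_\pi}(h).
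\]
In \eqref{eq:cone}, let $\Omega$ consist of the unit vectors within $Y^{-C}$ of $\pm e_n$, with $C$ large. In \eqref{eq:coneformula}, we may multiply $\kappa$ on the left by elements of $\mathrm{O}(n-1)\times\mathrm{O}(1)$, and so assume that $\kappa=1+O(Y^{-C})$. Then $\|\kappa\phi_\pi-\phi_\pi\|\ll1/Y$. By \eqref{eq:norm}, the measures $\nu_{\kappa\phi_\pi}$ and $\nu_{\phi_\pi}$ differ by $O(1/Y)$ in total variation. Lemma~\ref{lem:convex} gives
\begin{equation}\label{eq:I}
I_\pi(M)-\ell_\pi=\ell_\pi\int\Psi_0|\phi_\pi|^2+O(q^\epsilon/Y),\qquad\Psi_0=E_\Phi/\bar{E}_\Phi-1.
\end{equation}

The function $\Psi_0$ has mean zero, and $\Psi_0\ll Y^C(1+E_1)$. Let $H\geq 2$. If $\mu_1<1/H$, then $1+E_1\ll H^{n-1}E_{1/H}$ by \eqref{eq:minkowski}. By \eqref{eq:tail}, this region contributes $O(q^\epsilon Y^C/H)$ to \eqref{eq:I}. By Siegel's mean value theorem, it contributes $O(Y^C/H)$ to $\int\Psi_0$. We take $H$ to be a large power of $Y$, restrict $\Psi_0$ to $\mu_1\geq1/H$, and subtract its mean on that set. This changes \eqref{eq:I} by $O(q^\epsilon/Y)$, and the new function is $O(Y^C)$. Lemma~\ref{lem:QE} now gives
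\[
\sum_{\pi\in\cF}|I_\pi(M)-\ell_\pi|\ll q^\epsilon Q(Y^{-1}+Y^Cq^{-c})\ll q^\epsilon Q/Y,
\]
provided that $\eta$ is small enough.

Finally, $xX_\pi(x)$ is nondecreasing, and $|\det h|=1+O(1/Y)$ on the support of $\nu_{\phi_\pi}$. So for $Q/Y\leq M\leq QY$, there are $M^\pm=M(1+O(1/Y))$, independent of $\pi$, such that
\[
I_\pi(M^-)-O(q^\epsilon/Y)\leq X_\pi(M)\leq I_\pi(M^+)+O(q^\epsilon/Y).
\]
The proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We first combine Propositions~\ref{prop:short} and \ref{prop:edge} to obtain Theorem~\ref{thm:mean}. A short mollifier then gives Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
We must show that $\sum_\pi|X_\pi(x)-\ell_\pi|\ll q^\epsilon Qx^{-c}$. Let $\eta$ be as in Proposition~\ref{prop:edge}. For $x\geq Qq^\eta$, this follows from Lemma~\ref{lem:convex} and \eqref{eq:short}. For $Qq^{-\eta}\leq x\leq Qq^\eta$, it follows from Proposition~\ref{prop:edge}.

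Let $1\leq M\leq Qq^{-\eta/2}$. By \eqref{eq:cauchy}, the quantity $M(X_\pi(M)-X_\pi(M/2))$ is the value at $\pi$ of
\[
B=\sum_{M/2<|\mm|\leq M}|\chi_\mm|^2-\sum_{|\mm|\leq M/2}|\chi_\mm|^2=\sum_{d\leq M}\lambda_{\Ad}(d)\Big(\Big\lfloor\frac Md\Big\rfloor-2\Big\lfloor\frac{M}{2d}\Big\rfloor\Big).
\]
Lemma~\ref{lem:ST} gives $\|B\|_{\ST}\ll M^{1/2+\epsilon}$. By Proposition~\ref{prop:short} and the Cauchy--Schwarz inequality,
\[
\sum_{\pi\in\cF}|X_\pi(M)-X_\pi(M/2)|\ll q^\epsilon Q(q^{-c}+M^{-1/4}).
\]
For $x<Qq^{-\eta}$, sum this over $M=2x,4x,\dotsc$ until $M$ enters the range of Proposition~\ref{prop:edge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $x_0=q^{1/4}$ and $y=x_0^{\delta_0/10}$, and define
\[
\mathcal{M}_\pi(s)=\sum_{d\leq y}\frac{\mu_{\Ad}(d)(\pi)}{d^s},\qquad\kappa_\pi=\ell_\pi\mathcal{M}_\pi(1)-1.
\]
The sum up to $x$ of the Dirichlet coefficients of $L(s,\pi\times\tilde\pi)\mathcal{M}_\pi(s)-\zeta(s)$ is the value at $\pi$ of
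\[
B_x=\sum_{\substack{y<d_1d_2\leq x\\d_2\leq y}}\lambda_{\Ad}(d_1)\mu_{\Ad}(d_2)\Big\lfloor\frac{x}{d_1d_2}\Big\rfloor.
\]
Every highest weight $\sum_ik_i\varpi_i$ occurring in $\Ad^{\otimes k}$ has $\sum_ik_i\leq2k$. Hence $B_x$ is short for $x\leq x_0$. By \eqref{eq:short} and a dyadic application of Lemma~\ref{lem:ST},
\begin{equation}\label{eq:smallx}
\sum_{\pi\in\cF}|B_x(\pi)|\ll q^\epsilon Qxy^{-1/2},\qquad1\leq x\leq x_0.
\end{equation}
On the other hand,
\[
B_x(\pi)-\kappa_\pi x=\sum_{d\leq y}\mu_{\Ad}(d)(\pi)\frac xd\Big(X_\pi\Big(\frac xd\Big)-\ell_\pi\Big)+x-\lfloor x\rfloor.
\]
Since $\mu_{\Ad}(d)(\pi)\ll d^{1+\epsilon}$, Theorem~\ref{thm:mean} gives
\begin{equation}\label{eq:largex}
\sum_{\pi\in\cF}|B_x(\pi)-\kappa_\pi x|\ll q^\epsilon Qy^2x^{1-\delta_0},\qquad x\geq x_0.
\end{equation}

Comparing \eqref{eq:smallx} and \eqref{eq:largex} at $x=x_0$, we find that $\sum_\pi|\kappa_\pi|\ll q^\epsilon Qy^{-1/2}$. It follows that the left side of \eqref{eq:largex} is $O(Qy^{-1/4}x^{1-\delta_0/50})$ for all $x\geq1$. Therefore,
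\[
\sum_{\pi\in\cF}\Big(|\kappa_\pi|+\int_1^\infty\frac{|B_x(\pi)-\kappa_\pi x|}{x^{2-\delta_0/100}}\,dx\Big)\ll Qy^{-1/4}.
\]
The summand is thus at most $y^{-1/8}$ for all but $O(Qy^{-1/8})$ of the $\pi\in\cF$. Fix such a $\pi$. By partial summation and analytic continuation,
\[
L(s,\pi\times\tilde\pi)\mathcal{M}_\pi(s)-\zeta(s)=\frac{\kappa_\pi s}{s-1}+s\int_1^\infty\frac{B_x(\pi)-\kappa_\pi x}{x^{s+1}}\,dx,\qquad\Re(s)>1-\frac{\delta_0}{100}.
\]
Every zero of $L(s,\pi\times\tilde\pi)$ in this half-plane consequently satisfies
\[
|\zeta(s)|\leq y^{-1/8}|s|\big(1+|s-1|^{-1}\big).
\]
Because $\zeta$ has a pole at $1$ and $q$ is large, this forces $|s-1|\gg1$. Hence $\zeta(s)\ll y^{-1/8}|s|$. Theorem~\ref{thm:main} follows with $\delta=\delta_0/1000$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Littlewood's argument \cite[Theorem~14.2]{Titchmarsh} shows that \eqref{eq:zeta} implies $1/\zeta(s)\ll(|\Im(s)|+1)^\epsilon$ for $\Re(s)\geq15/16$. So item (1) follows from Theorem~\ref{thm:main}.

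Let $\pi$ satisfy item (1), and write $L(s)=L(s,\pi\times\tilde\pi)$. By \eqref{eq:convex} and the Borel--Carath\'eodory theorem,
\begin{equation}\label{eq:logder}
\frac{L'}{L}(s)+\frac{1}{s-1}\ll\log q,\qquad\Re(s)\geq1-\frac\delta2,\quad|\Im(s)|\leq\frac{q^\delta}{2}.
\end{equation}
We also have $\Lambda_{\pi\times\tilde\pi}(m)\geq0$. Let $z=(\log q)^{2/\delta}$ and $1<\sigma\leq\sigma_1=1+1/\log z$. Mellin inversion and \eqref{eq:logder} give
\[
0\leq\sum_{m=1}^\infty\frac{\Lambda_{\pi\times\tilde\pi}(m)}{m^\sigma}e^{-m/z}=-\frac{L'}{L}(\sigma)+\Gamma(1-\sigma)z^{1-\sigma}+O(1)=-\frac{L'}{L}(\sigma)-\frac{1}{\sigma-1}+O(\log z).
\]
Integrating over $\sigma$, we obtain $\ell_\pi\gg(\sigma_1-1)L(\sigma_1)\geq1/\log z$. This is item (2).

For item (3), majorize and minorize the sharp cutoff by smooth ones with transitions of length $x/Y$. Start from the line $\Re(s)=1+1/\log x$, where $(L'/L)(s)\ll\log(qx)$ by nonnegativity and \eqref{eq:logder}. Move the part with $|\Im(s)|\leq q^\delta/2$ to $\Re(s)=1-\delta/2$. This gives the main term $x$ with an error
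\[
\ll x/Y+Y^2x^{1-\delta/2}\log q+Y^2xq^{-2\delta}\log(qx).
\]
Choose $Y=\min(x,q)^{\delta/6}$. All three items then hold with $\delta/6$ in place of $\delta$.
\end{proof}

\end{document}
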